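# One suspension suffices: homotopy invariance of suspended configuration spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Knudsen and Malin proved that the suspension spectrum of the configuration space $F(M,k)$ of a tame manifold is a proper homotopy invariant. We prove that the single suspension $\Sigma F(M,k)$ is already a proper homotopy invariant, for every topological manifold and every $k$. This is optimal. For closed manifolds we also desuspend the equivariant theorem: $S^{3\rho}\wedge F(M,k)_+$, where $\rho$ is the permutation representation, is a homotopy invariant as a genuine $S_k$-space. The latter result holds for all generalized configuration spaces.

## 1. Introduction

Manifolds are second countable topological manifolds of pure dimension and without boundary. They need not be compact, tame, orientable or triangulable. Let $F(M,k)\subset M^k$ be the space of $k$-tuples of distinct points.

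### Known results

Longoni and Salvatore [LS] showed that $F(M,2)$ is not a homotopy invariant of closed manifolds: it distinguishes the lens spaces $L_{7,1}$ and $L_{7,2}$. There are positive results under connectivity hypotheses. Levitt [Le] treated $k=2$ for closed 2-connected manifolds. Campos–Willwacher [CW] and Idrissi [I1] treated the real homotopy type for closed simply connected smooth manifolds. See Idrissi [I2] for recent work on highly connected manifolds.

For arbitrary fundamental groups, the best previous results known to me are the following.

* **Aouina–Klein** [AK]. If $M,N$ are homotopy equivalent closed $r$-connected PL $d$-manifolds, $r\ge0$, then $\Sigma^aF(M,k)\simeq\Sigma^aF(N,k)$ for
$$a=\max\{(k-2)d-r+3,\ 0\}.$$
For simple homotopy equivalences, the constant $3$ can be replaced by $2$.
* **Knudsen** [K, Theorem C] and **Malin** [Ma, Theorem 1.1]. If $M,N$ are properly homotopy equivalent tame manifolds, there is a Borel $S_k$-equivariant equivalence $\Sigma^\infty_+F(M,k)\simeq\Sigma^\infty_+F(N,k)$. Malin extends this to generalized configuration spaces.

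### New results

**Theorem A.** *If $M$ and $N$ are properly homotopy equivalent manifolds, then for every $k\geq1$,*
$$\Sigma F(M,k)\simeq \Sigma F(N,k).$$

This replaces a number of suspensions growing like $kd$ by one. By [LS], one cannot be replaced by zero. The proof is fibrewise over $N^k$. For connected manifolds of dimension at least three, it therefore also applies to the universal covers of the configuration spaces, which are the spaces distinguished in [LS].

For the equivariant result, let $\mathcal D$ be a set of partitions of $\{1,\dots,k\}$, invariant under a subgroup $G\le S_k$. Let $\Delta_{\mathcal D}(M)\subset M^k$ consist of the tuples that are constant on the blocks of at least one partition in $\mathcal D$. Put $F_{\mathcal D}(M)=M^k-\Delta_{\mathcal D}(M)$. These are the generalized configuration spaces of [Ma, §6]. They include $F(M,k)$, and the action of $G$ need not be free. Let $\rho=\mathbb R^k$ be the permutation representation.

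**Theorem B.** *Let $M,N$ be homotopy equivalent closed connected manifolds. For all $k$, $\mathcal D$ and $G$, there are*

1. *a $G$-homotopy equivalence $S^{3\rho}\wedge F_{\mathcal D}(M)_+\simeq_G S^{3\rho}\wedge F_{\mathcal D}(N)_+$;*
2. *a homotopy equivalence $S^{3}\wedge F_{\mathcal D}(M)_+\simeq S^{3}\wedge F_{\mathcal D}(N)_+$.*

For closed manifolds, part 1 replaces the Borel equivalences of spectra in [K, Ma] by genuine equivariant equivalences of spaces. Along the way we also remove tameness from the Knudsen–Malin theorem (Corollary 3.2).

We do not claim that the equivalence in Theorem A is equivariant, or that the constant $3$ in Theorem B is optimal.

### Method and credit

Section 3 constructs a fibrewise stable equivalence by a sheaf-theoretic version of the duality argument in [Ma]. Section 4 desuspends it when $k=2$. There is one obstruction, and we use the symmetry interchanging the two points to show that it vanishes. Section 5 passes from two points to $k$ points, using the same suspension coordinate at every step.

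Fibrewise suspension was used for this problem in [AK]. Lemma 4.2(b) is close to the homotopy invariance of the tangent sphere fibration [BW, D]. The induction in Section 5 follows the Fadell–Neuwirth fibrations [FN]. Theorem B uses codimension-three embedding theory, as [AK] does, but applies it to $M$ instead of to the fat diagonal.

## 2. Conventions

We work in the $\infty$-categories of spaces and spectra, so pullbacks, colimits and cofibres are homotopy ones. A space $Y$ over $B$ is identified with the family $b\mapsto Y_b$ of its homotopy fibres. For objects over $B$, the operations $(-)_+$, $\wedge$, $\Sigma^\infty$ and $Q=\Omega^\infty\Sigma^\infty$ are applied fibrewise, and $\Sigma_B$ is fibrewise reduced suspension.

For $g:B'\to B$, let $g_\sharp$ be the left adjoint of pullback. It commutes with cofibres, with $\Sigma^\infty$, and with base change. It sends $Y_+$ to $Y_+$, where $Y$ is regarded over $B$ by composition.

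For $Y$ over $B$, define $C_B(Y)$ by the fibrewise cofibre sequence
$$Y_+\longrightarrow S^0\xrightarrow{\ e\ }C_B(Y)\longrightarrow\Sigma_BY_+. \tag{2.1}$$
Its fibres are the unreduced suspensions of the $Y_b$. It has the following universal property.

**(U)** Let $X$ be a pointed space over $B$ with a map $e:S^0\to X$. A map $C_B(Y)\to X$ under $S^0$ is the same as a section of $X$ over $Y\times[0,1]$ that equals the base point at $0$ and $e$ at $1$. A map $\Sigma^\infty C_B(Y)\to\Sigma^\infty X$ under $\mathbb S$ is the same as such a section of $QX$.

Manifolds are Euclidean neighbourhood retracts (ENRs) and have the homotopy type of finite-dimensional CW complexes. We use Poincaré–Alexander duality with local coefficients. In particular:

**(V)** A connected noncompact $n$-manifold has zero cohomology in degrees $\ge n$, with any local coefficients.

Properly homotopy equivalent manifolds have the same dimension, which is detected by $H_c^*(-;\mathbb Z/2)$.

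## 3. The fibrewise stable equivalence

**Proposition 3.1.** *Let $g:W'\to W$ be a proper homotopy equivalence of manifolds that restricts to a proper homotopy equivalence $K'\to K$ of closed subsets. Put $U=W-K$ and $U'=W'-K'$. There is an equivalence over $W$ and under $\mathbb S$,*
$$\theta:\Sigma^\infty C_W(U)\to\Sigma^\infty C_W(U').$$
*It is **local** in the following sense. If $j:V\hookrightarrow W$ is an open neighbourhood of $K$ and $V'=g^{-1}V$, then $\theta\simeq j_\sharp\theta_V$ for a map*
$$\theta_V:\Sigma^\infty C_V(V-K)\to\Sigma^\infty g_\sharp C_{V'}(V'-K').$$
*Here the source and target of $j_\sharp\theta_V$ are identified with those of $\theta$ by excision.*

*Proof.* We use the six operations for sheaves of spectra on locally compact Hausdorff spaces [Vo]. We need two standard facts about a manifold $W$; see [Vo] and [Lu, Appendix A].

First, spectra $E$ over $W$ are the same as locally constant sheaves, and
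$$\operatorname{map}(\Sigma^\infty C_W(U),E)=\operatorname{fib}\big(\Gamma(W;E)\to\Gamma(U;E)\big)=:\Gamma_K(W;E).$$

Second, for $p:W\to *$ we have $p^!\simeq p^!\mathbb S\otimes p^*$, and $p^!\mathbb S$ is locally a shift of the constant sheaf $\mathbb S$. Hence every locally constant $E$ is locally of the form $p^!E_0$. It also follows that $L=g^!\mathbb S$ is locally constant and invertible, and that $L\otimes g^*E\simeq g^!E$.

*Step 1: proper homotopy invariance of Borel–Moore homology.* Fix a locally constant $E$. For a proper map $a:Z\to W$, put $\mathrm{BM}(Z)=\Gamma(Z;a^!E)$. This is covariant for maps over $W$. We claim that it inverts those maps whose underlying map is a proper homotopy equivalence.

Let $a:Z\times[0,1]\to W$ be proper. The cofibre of $\mathrm{BM}(Z\times0)\to \mathrm{BM}(Z\times[0,1])$ is the spectrum of global sections of the sheaf
$$O\longmapsto\Gamma(O\times(0,1];a^!E)$$
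on $Z$. For every sufficiently small open $O$, there is a subdivision $0=t_0<\dots<t_m=1$ such that $a(O\times[t_{i-1},t_i])$ lies in an open set where $E\simeq p^!E_i$. The localization sequences give $\Gamma(O\times(0,1];a^!E)$ a finite filtration with quotients
$$\operatorname{map}\big(\Gamma_c(O\times(t_{i-1},t_i];\mathbb S),E_i\big).$$
These vanish, because a half-open interval has zero compactly supported cohomology. So the sheaf is zero.

By symmetry, $\mathrm{BM}$ inverts both end inclusions. It therefore inverts any map properly homotopic to an identity, and the claim follows by two-out-of-six. In particular, the counit $g_*g^!E\to E$ induces equivalences
$$t:\Gamma(W';g^!E)\to\Gamma(W;E),\qquad t:\Gamma_{K'}(W';g^!E)\to\Gamma_K(W;E).$$

*Step 2: trivializing $L$.* Choose $\mu:\mathbb S\to L$ with $t(\mu)\simeq1$. The natural composite
$$\Gamma(W;E)\xrightarrow{g^*}\Gamma(W';g^*E)\xrightarrow{\mu}\Gamma(W';g^!E)\xrightarrow{t}\Gamma(W;E)\tag{3.1}$$
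sends $1$ to $1$ when $E=\mathbb S$. By Yoneda it is the identity. Its outer maps are equivalences, so its middle map is too.

Let $D$ be the cofibre of $\mu$. Since $g$ is a homotopy equivalence, we have shown that $\Gamma(W';D\otimes E')=0$ for every locally constant $E'$ on $W'$. The sheaf $D$ is dualizable. Taking $E'=D^\vee$ gives $\operatorname{map}(D,D)=0$. Thus $\mu$ is an equivalence.

*Step 3.* We now have a natural equivalence
$$t\mu:\Gamma_{K'}(W';g^*E)\to\Gamma_K(W;E).$$
By Yoneda it defines $\theta$. It commutes with forgetting supports, so (3.1) makes $\theta$ a map under $\mathbb S$.

The same formula, using $\mu|_{V'}$ and the proper map $V'\to V$, defines a natural map $\Gamma_{K'}(V';g^*E)\to\Gamma_K(V;E)$ for locally constant $E$ on $V$. This defines $\theta_V$. On sheaves restricted from $W$ it agrees with the preceding map, which says that $j_\sharp\theta_V\simeq\theta$. ∎

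**Corollary 3.2.** *Let $f:M\to N$ be a proper homotopy equivalence. Put $W=N^k$, $U=F(N,k)$ and $U'=F(M,k)$. There is a Borel $S_k$-equivariant equivalence*
$$\theta:\Sigma^\infty C_W(U)\to\Sigma^\infty C_W(U')$$
*over $W$ and under $\mathbb S$. Its underlying map is local for invariant neighbourhoods of the fat diagonal. In particular, $\Sigma^\infty_+F(M,k)\simeq\Sigma^\infty_+F(N,k)$ Borel equivariantly.*

*Proof.* Write $G=S_k$. An equivariant map over $W$ means a map over the Borel construction $W_{hG}$. Choose a highly connected closed free $G$-manifold $J$, such as a Stiefel manifold of $k$-frames. Apply Proposition 3.1 to
$$M^k\times_GJ\to N^k\times_GJ$$
and the closed subsets given by the fat diagonals. Its hypotheses hold because $k$-th powers of proper maps and homotopies are equivariant and preserve fat diagonals.

Let $X=C_{W_{hG}}(U'_{hG})$. By (U), we obtain a section of $QX$ over $(U\times_GJ)\times[0,1]$. If $J$ is sufficiently highly connected, the bundle $U\times_GJ\to U/G\simeq U_{hG}$ has a section, and the associated map $U\to J$ is nullhomotopic. Pulling back along this section and applying (U) gives $\theta$ over $W_{hG}$.

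By the nullhomotopy, the underlying map of $\theta$ is homotopic to the base change, along $W\to W\times_GJ$, of the map from Proposition 3.1. Hence it is an equivalence and is local. For the last assertion, take fibres of the maps from $\mathbb S$ and push forward to $BG$. ∎

## 4. Two points

**Theorem 4.1.** *Let $f:M\to N$ be a proper homotopy equivalence of connected manifolds of dimension $d\ge2$. Then*
$$C_{N^2}(F(N,2))\simeq C_{N^2}(F(M,2))$$
*as pointed spaces over $N^2$ and under $S^0$.*

Use the notation of Corollary 3.2 with $k=2$, and put $X=C_W(U')$. Let $\tau$ be the interchange of coordinates and $\Delta:N\to W$ the diagonal.

### 4.1. Local structure

Since $N$ is an ENR, the diagonal has a $\tau$-invariant open neighbourhood $j:V\hookrightarrow W$ on which the two projections are homotopic relative to the diagonal. Thus $j\simeq\Delta p$, where $p=\mathrm{pr}_1|_V$. Excision and locality give
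$$C_W(U)\simeq\Delta_\sharp T,\qquad X\simeq\Delta_\sharp T',\qquad\theta\simeq\Delta_\sharp\alpha. \tag{4.1}$$
Here $T=(\mathrm{pr}_1)_\sharp C_W(U)$, $T'=(\mathrm{pr}_1)_\sharp X$, and $\alpha=p_\sharp\theta_V:\Sigma^\infty T\to\Sigma^\infty T'$.

The projection $(N^2,F(N,2))\to N$ is a bundle of pairs. So $T_x$ is the cofibre of $N-\{x\}\to N$, which is $S^d$. The same argument for $M$ shows that $T'$ has fibre $S^d$. By (4.1), the fibres of $C_W(U)$ and $X$ are equivalent to $S^d\wedge(\Omega N)_+$. In particular they are $(d-1)$-connected.

### 4.2. The obstruction

If $Z$ is a $(d-1)$-connected pointed space, then $Z\to QZ$ is $(2d-1)$-connected, and naturally in $Z$,
$$A(Z):=\pi_{2d}(QZ,Z)\cong\frac{H_dZ\otimes H_dZ}{\langle a\otimes b-(-1)^d\,b\otimes a\rangle}.\tag{4.2}$$
Indeed, $QZ$ has a natural filtration with first stage $Z$ and successive quotients the extended powers $(Z^{\wedge i})_{hS_i}$ [May]. Since $3d\ge2d+2$, relative Hurewicz identifies $A(Z)$ with $H_{2d}$ of the second extended power. We write $ab$ for the class of $a\otimes b$.

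Let $A$ be the local system $b\mapsto A(X_b)$ on $W$. By (U), $\theta$ is a section of $QX$ over $U\times[0,1]$ with a given lift to $X$ at both ends. The primary obstruction to extending this lift is
$$o\in H^{2d}(U\times[0,1],U\times\{0,1\};A)=H^{2d-1}(U;A).$$
By (V), there are no higher obstructions. If $o=0$, we obtain a map $C_W(U)\to X$ under $S^0$ that stabilizes to $\theta$. On fibres it is a homology isomorphism of simply connected spaces, hence an equivalence. **It remains to prove that $o=0$.**

If $N$ is noncompact, apply (V) to the base and fibre of $N-\{x\}\to U\to N$. The Serre spectral sequence gives $H^{2d-1}(U;A)=0$, and we are done. From now on $N$ and $M$ are closed.

### 4.3. The coefficient module

Put $\pi=\pi_1M\cong\pi_1N$ and $\Gamma=\pi\times\pi$, and let $\Pi\le\Gamma$ be the diagonal subgroup. The group $\Gamma\rtimes\langle\tau\rangle=\pi_1(W_{hS_2})$ acts on $\widetilde M^2$, where $\widetilde M$ is the universal cover.

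The preimage of the diagonal in $\widetilde M^2$ is the disjoint union of the graphs $\{(um,m):m\in\widetilde M\}$, for $u\in\pi$. These are permuted by the rules
$$(a,b)\cdot u=aub^{-1},\qquad\tau\cdot u=u^{-1}.\tag{4.3}$$
Let $\widetilde U'$ be the complement of the graphs. The Serre spectral sequence over the simply connected space $\widetilde M^2$, followed by Alexander duality, gives
$$H_d(X_b)\cong H_d(\widetilde M^2,\widetilde U')\cong\bigoplus_{u\in\pi}\mathbb Ze_u.$$
The first isomorphism is equivariant, and the summands are permuted according to (4.3).

Choose the generators so that $e_u=(u,1)e_1$. The stabilizer $\Pi\times\langle\tau\rangle$ acts on $e_1$ by a character $\eta$ with values in $\{\pm1\}$. Writing $\eta(h)$ for $\eta(h,h)$, we get
$$(h,h)e_u=\eta(h)e_{huh^{-1}},\qquad \tau e_u=(u^{-1},1)(u,u)\tau e_1=\eta(\tau)\eta(u)e_{u^{-1}}.$$

The orientation character of $\widetilde N^2$ is trivial on $\Pi$ and equals $(-1)^d$ on $\tau$. Let $\mathsf A$ be $A$ twisted by this character. In $\mathsf A$ we therefore have
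$$
\begin{aligned}
e_ue_v&=(-1)^de_ve_u,\\
(h,h)(e_ue_v)&=e_{huh^{-1}}e_{hvh^{-1}},\\
\tau(e_ue_v)&=(-1)^d\eta(u)\eta(v)\,e_{u^{-1}}e_{v^{-1}}.
\end{aligned}\tag{4.4}
$$

Duality identifies the coboundary $\delta:H^{2d-1}(U;A)\to H^{2d}(W,U;A)$, up to sign, with
$$\partial:H_1(W,\Delta N;\mathsf A)\to H_0(\Delta N;\mathsf A).$$
The duality isomorphisms commute with $\tau$.

Let $I=\ker(\mathbb Z[\pi]\to\mathbb Z)$, with the action (4.3). The preimage of the pair $(W,\Delta N)$ in $\widetilde N^2$ has relative homology $H_0=0$ and $H_1=I$. Hence $\partial$ is the map of coinvariants
$$\partial:(I\otimes\mathsf A)_\Gamma\longrightarrow(\mathbb Z[\pi]\otimes\mathsf A)_\Gamma=\mathsf A_\Pi,\tag{4.5}$$
on which $\tau$ acts diagonally.

### 4.4. Two constraints on the obstruction

**Lemma 4.2.** *(a) $o=(1+\tau)o'$ for some $o'\in H^{2d-1}(U;A)$. (b) $\delta o=0$.*

*Proof.* (a) Since $\theta$ is equivariant, the lifting problem descends along the double cover $q:U\to U/\tau$. Thus $A=q^*\bar A$ on $U$, and $o=q^*\bar o$. The transfer
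$$H^{2d-1}(U;A)\to H^{2d-1}(U/\tau;\bar A)$$
is induced by the surjection $q_*q^*\bar A\to\bar A$. It is onto, because $H^{2d}(U/\tau;-)=0$ by (V). Choose $o'$ with transfer $\bar o$. Then $o=q^*\bar o=(1+\tau)o'$.

(b) A pointed map $C_W(U)\to QX$ is a section over the mapping cylinder of $U\to W$ that is trivial on the free end. Consider the problem of lifting $\theta$ to $X$ relative to this end only, forgetting the prescribed lift $e$ on $W$. By naturality, its primary obstruction is $\pm\delta o$.

By (4.1) and adjunction, this is the problem of lifting
$$T\xrightarrow{\alpha}QT'\to Q\Delta^*X$$
to $\Delta^*X$ over $N$. Its obstruction is the image of the obstruction to lifting $\alpha$ to $T'$, which has coefficients in $A'=A(T')$.

For any local system $L$ on $N$, the cohomology of $T$ relative to its base section, in degree $2d$, is
$$H^{2d}(V,V-\Delta N;p^*L)\cong H_0(N;L),$$
naturally in $L$. So the dual of $\delta o$ lies in the image of $A'_\Pi\to\mathsf A_\Pi$.

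Since $X\simeq\Delta_\sharp T'$, the $\Gamma$-module $H_d(X_b)$ is induced from the infinite cyclic $\Pi$-module $H_d(T'_x)$. By (4.2), the squares of the translates of a generator span a $\Gamma$-direct summand $\operatorname{Ind}_\Pi^\Gamma A'$ of $\mathsf A$. Therefore the composite
$$A'_\Pi\to\mathsf A_\Pi\to\mathsf A_\Gamma$$
is injective. Its second map is dual to $H^{2d}(W,U;A)\to H^{2d}(W;A)$, which kills $\delta o$. Hence $\delta o=0$. ∎

### 4.5. The constraints force vanishing

The next lemma, together with Lemma 4.2, gives $o=0$ and completes the proof of Theorem 4.1.

**Lemma 4.3.** *Let $z'\in(I\otimes\mathsf A)_\Gamma$ and $z=(1+\tau)z'$. If $\partial z=0$, then $z=0$.*

*Proof.* The module $\mathsf A$ is the direct sum of the cyclic groups generated by the $e_ue_v$. They are indexed by unordered pairs $\{u,v\}$, with $u=v$ allowed, and are infinite cyclic when $u\neq v$.

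Each $\Gamma$-orbit of pairs is preserved by $\tau$, since $(u^{-1},v)\{u,v\}=\{v^{-1},u^{-1}\}$. We may therefore replace $\mathsf A$ by the summand belonging to a single orbit $\mathcal O$.

*Step 1: the kernel of $\partial$.* The long exact sequence in group homology gives
$$\ker\partial\cong\operatorname{coker}\big(H_1(\Pi;\mathsf A)\to H_1(\Gamma;\mathsf A)\big).$$
Choose $\{1,c\}\in\mathcal O$. Let $\Lambda\le\Gamma$ be its stabilizer, and let $\Lambda_0\le\Lambda$ fix both members. Then $\Lambda_0\le\Pi$, and $\Lambda_0$ has index at most two in $\Lambda$.

We have $\mathsf A=\operatorname{Ind}_\Lambda^\Gamma L$, where $L$ is generated by $e_1e_c$. By (4.4), $\Lambda_0$ acts trivially on $L$. Shapiro's lemma and the five-term exact sequence show that $\ker\partial$ is a quotient of
$$\operatorname{coker}\big(H_1(\Lambda_0;L)\to H_1(\Lambda;L)\big)=H_1(\Lambda/\Lambda_0;L).$$
This vanishes if $\Lambda=\Lambda_0$, in particular if $c=1$. It also vanishes if $\Lambda/\Lambda_0$ acts on $L\cong\mathbb Z$ by the sign. In these cases we are done.

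In the remaining case the group is $\mathbb Z/2$, and $\mathsf A\cong\mathbb Z[\mathcal O]$ as a $\Gamma$-module. The basis element $P=\{u,v\}$ is $\pm e_ue_v$. For any $P\in\mathcal O$ and any $\gamma\in\Gamma$ interchanging its two members, the loop $\gamma$ with coefficient $P$ represents the generator of this $\mathbb Z/2$. So $\ker\partial$ has order at most two and is generated by
$$\kappa=([\gamma\cdot1]-[1])\otimes P.$$
If $\gamma$ can be chosen in $\Pi$ for some $P$, then $\kappa=0$ and we are done. Assume from now on that no element of $\Pi$ interchanges the members of any pair in $\mathcal O$.

*Step 2: a homomorphism detecting $\kappa$.* By this assumption we can choose a member $s(P)\in P$ for every $P\in\mathcal O$, equivariantly for $\Pi$. Since $\tau$ commutes with $\Pi$, we can also arrange that
$$s(\tau P)=\tau s(P)\quad\text{whenever }\tau P\notin\Pi P.\tag{4.6}$$
Using $\pi=\Gamma/\Pi$, extend $s$ to a $\Gamma$-equivariant choice $s(x,P)\in P$ for $(x,P)\in\pi\times\mathcal O$, with $s(1,P)=s(P)$.

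Write $\langle a,b\rangle\in\mathbb Z/2$ for $0$ if $a=b$ and $1$ otherwise. Define homomorphisms from the source and target of (4.5) to $\mathbb Z/2$ by
$$
\begin{aligned}
\xi\big(([x]-[y])\otimes P\big)&=\langle s(x,P),\,s(y,P)\rangle,\\
\beta([x]\otimes P)&=\langle s(\tau x,\tau P),\,\tau s(x,P)\rangle.
\end{aligned}
$$
They are well defined because $s$ is $\Gamma$-equivariant and because $\langle a,b\rangle+\langle b,c\rangle=\langle a,c\rangle$ on a two-element set. The same identity gives
$$\xi\circ(1+\tau)=\beta\circ\partial.\tag{4.7}$$
Moreover $\xi(\kappa)=1$, because $s(\gamma\cdot1,P)=\gamma s(1,P)\ne s(1,P)$. Thus $\xi$ is injective on $\ker\partial$. By (4.7), it suffices to show that $\beta(\partial z')=0$.

*Step 3: the sign.* The group $\mathsf A_\Pi$ is free abelian on $\mathcal O/\Pi$, and $\tau$ permutes this basis up to sign. Suppose that $\beta$ is nonzero on the basis element $[P]$, where $P=\{u,v\}$.

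By (4.6), $\tau P=hP$ for some $h\in\Pi$. Then $hs(P)=s(\tau P)\ne\tau s(P)$, so $h^{-1}\tau$ interchanges $u$ and $v$. In particular $v$ is conjugate to $u^{-1}$, and $\eta(u)\eta(v)=1$. By (4.4),
$$h^{-1}\tau(e_ue_v)=(-1)^de_ve_u=e_ue_v.$$
Thus $\tau[P]=+[P]$. The coefficient of $[P]$ in $(1+\tau)\partial z'=\partial z=0$ is therefore twice its coefficient in $\partial z'$, so the latter is zero.

This holds for every basis element on which $\beta$ is nonzero. Hence $\beta(\partial z')=0$. ∎

## 5. Proof of Theorem A

### 5.1. Maps defined after one suspension

For spaces $Y,Z$ over $B$, an *arrow* $\phi:Y\rightsquigarrow Z$ is a pointed map $\Sigma_BY_+\to\Sigma_BZ_+$ over $B$. Ordinary maps give arrows, and arrows can be composed and pulled back.

For $b\in B$ and a field $\mathbb F$, write $\mathcal H(Y)=H_*(Y_b;\mathbb F)$. An arrow induces a map $\phi_*:\mathcal H(Y)\to\mathcal H(Z)$. Statements about $\mathcal H$ below are meant for all $b$ and $\mathbb F$.

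Arrows can be multiplied without adding a suspension. Given $\phi:Y\rightsquigarrow Z$ and $\psi:Y'\rightsquigarrow Z'$, define
$$\phi\times\psi:Y\times_BY'\rightsquigarrow Z\times_BZ'$$
as the fibrewise composite
$$Y_+\wedge S^1\wedge Y'_+\xrightarrow{\phi\wedge1}Z_+\wedge S^1\wedge Y'_+\xrightarrow{1\wedge\psi}Z_+\wedge S^1\wedge Z'_+.\tag{5.1}$$
It induces $\phi_*\otimes\psi_*$ on $\mathcal H$.

**Lemma 5.1.** *Let $X=U\cup V$ be an open cover of a space over $B$. There is an arrow from the homotopy pullback,*
$$r:U\times_XV\rightsquigarrow U\cap V,$$
*whose composites with the inclusions into $U$ and $V$ induce the same maps on $\mathcal H$ as the two projections.*

*Proof.* Let $J$ be the homotopy pushout of $U\leftarrow U\times_XV\to V$. There is a canonical map $J\to X$ under $U\sqcup V$. The space $X$ is the homotopy pushout of $U\leftarrow U\cap V\to V$. Taking fibrewise cofibres of the maps from $U_+\vee V_+$ therefore gives
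$$r:\Sigma_B(U\times_XV)_+\to\Sigma_B(U\cap V)_+.$$
This commutes with the connecting maps to $\Sigma_BU_+\vee\Sigma_BV_+$. On homology those maps are $(\mathrm{pr}_U,-\mathrm{pr}_V)$ and $(\mathrm{incl}_U,-\mathrm{incl}_V)$, respectively. ∎

### 5.2. Removing one diagonal at a time

**Proposition 5.2.** *Let $f:M\to N$ be a proper homotopy equivalence of connected manifolds of dimension at least two. Over $B=N^k$ there is an arrow $F(N,k)\rightsquigarrow F(M,k)$ inducing an isomorphism on $\mathcal H$.*

*Proof.* Take cofibres of the maps from $S^0$ in Theorem 4.1. By (2.1), this gives an arrow
$$\psi:F(N,2)\rightsquigarrow F(M,2)$$
over $N^2$. It is an equivalence and commutes with the connecting maps to $S^1$. Thus $\psi_*$ is an isomorphism commuting with the augmentations to $\mathbb F$.

For $L\in\{M,N\}$ and $0\le i<j\le k$, put
$$U_{j,i}(L)=\{x\in L^k: x_1,\dots,x_{j-1}\text{ are distinct and }x_j\notin\{x_1,\dots,x_i\}\}.$$
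Since $U_{j,j-1}=U_{j+1,0}$, these sets form a decreasing chain from $L^k$ to $F(L,k)$. We construct arrows $U_{j,i}(N)\rightsquigarrow U_{j,i}(M)$ over $B$ by induction along the chain. We require that they induce isomorphisms on $\mathcal H$ commuting with the inclusions in the chain. The first arrow is the inverse of $f^k$.

For the step from $U_{j,i-1}$ to $U_{j,i}$, suppress $L$ and write
$$X=U_{j,0},\qquad U=U_{j,i-1},\qquad Y=\{x\in L^k:x_i\ne x_j\},\qquad V=X\cap Y.$$
Then $U\cap V=U_{j,i}$. Also $U\cup V=X$: if $x\in X$ and $x_j=x_i$, then $x_j$ differs from $x_1,\dots,x_{i-1}$.

We claim that the natural map is an equivalence
$$V\simeq X\times_BY.\tag{5.2}$$
Omit the unconstrained coordinates $x_{j+1},\dots,x_k$. Then $X$ and $V$ are the pullbacks of the fibre bundles $L^2\to L$ and $F(L,2)\to L$ along $x_i:F(L,j-1)\to L$. Pasting homotopy pullback squares gives $V\simeq X\times_{L^2}F(L,2)$, which is (5.2).

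It follows that $U\times_XV\simeq U\times_BY$. Since $Y_b$ is nonempty, it also follows that $\mathcal H(V)\to\mathcal H(X)$ is onto. The fibrewise Mayer–Vietoris sequence therefore becomes
$$0\to\mathcal H(U\cap V)\to\mathcal H(U)\oplus\big(\mathcal H(X)\otimes\mathcal H(Y)\big)\to\mathcal H(X)\to0.\tag{5.3}$$

The arrows $\phi_X$ and $\phi_U$ have already been constructed. Pulling back $\psi$ along the $(i,j)$ projection gives $\psi_Y:Y(N)\rightsquigarrow Y(M)$. Define $\phi_{U\cap V}$ as the composite
$$(U\cap V)(N)\longrightarrow(U\times_BY)(N)\ \overset{\phi_U\times\psi_Y}{\rightsquigarrow}\ (U\times_BY)(M)\ \overset{r}{\rightsquigarrow}\ (U\cap V)(M).$$

By Lemma 5.1, the following identities hold on $\mathcal H$:
$$\mathrm{incl}_U\,\phi_{U\cap V}=\phi_U\,\mathrm{incl}_U,\qquad
\mathrm{incl}_V\,\phi_{U\cap V}=(\phi_X\otimes\psi_Y)\,\mathrm{incl}_V.$$
The first uses that $\psi_Y$ preserves augmentations. The second uses that $\phi_U$ and $\phi_X$ commute with $U\subset X$ on $\mathcal H$.

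The same two facts give compatibility with the right-hand map in (5.3). We thus have a map from the sequence (5.3) for $N$ to the one for $M$. It is an isomorphism on the middle and right terms, hence on the left term. The first identity gives the required compatibility with the chain, which completes the induction. ∎

### 5.3. Conclusion

Suppose first that $M,N$ are connected and $d\ge2$. The cofibre of the arrow in Proposition 5.2 has fibres that are acyclic over every field, hence over $\mathbb Z$. Pushing forward to a point gives an integral homology isomorphism
$$\Sigma\big(F(N,k)_+\big)\to\Sigma\big(F(M,k)_+\big).$$

For a connected space $Y$ we have $\Sigma(Y_+)\simeq\Sigma Y\vee S^1$. The configuration spaces are connected, so including one summand and projecting onto the other gives a map
$$\Sigma F(N,k)\to\Sigma F(M,k)$$
that is an isomorphism on homology in degrees at least two. Both spaces are simply connected, so it is a homotopy equivalence.

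The same argument applies after pulling the arrow back to the universal cover of $N^k$. For $d\ge3$, this gives the assertion about universal covers in the introduction.

If $d\geq2$ and $N$ is disconnected, each component of $F(N,k)$ is a finite product of configuration spaces of components of $N$. Apply (5.1) over a point and argue as above. This shows that corresponding components of $F(N,k)$ and $F(M,k)$ have equivalent suspensions. The suspension of a disjoint union is the wedge of the suspensions of its components and one circle for each component but one, so the result follows.

Finally, properly homotopy equivalent manifolds of dimension at most one are homeomorphic. This proves Theorem A. ∎

## 6. Proof of Theorem B

If $d\le2$, then $M$ and $N$ are homeomorphic, so assume $d\ge3$. We use Pedersen's topological version of the Browder–Casson–Haefliger–Sullivan–Wall embedding theorem, in the following special case.

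**Theorem** [P, Theorem 7]. *A homotopy equivalence from a closed $p$-manifold to a $q$-manifold, with $q\ge6$ and $q-p\ge3$, is homotopic to a locally flat embedding.*

### 6.1. A collapse map

Choose a locally flat embedding $i:M\to N\times\operatorname{int}D^3$ that is a homotopy equivalence, and put $f=\mathrm{pr}_N\circ i$.

Let $Y=(N\times D^3)-i(M)$. Since the codimension is three, the inclusion $N\times S^2\to Y$ induces an isomorphism on fundamental groups. For any local system $L$ on $N$, duality gives
$$H_j(Y,N\times S^2;L)\cong H^{d+3-j}(N\times D^3,i(M);L\otimes\mathrm{or})=0.$$
Hence $Y$ retracts onto $N\times S^2$.

Take the $S^2$-coordinate of a retraction, and multiply it by a continuous function that vanishes exactly on $i(M)$ and equals $1$ on $N\times S^2$. Extend by zero over $i(M)$ and by the projection outside $N\times D^3$. This gives a map
$$\varphi:N\times\mathbb R^3\to\mathbb R^3,\qquad\varphi^{-1}(0)=i(M).$$

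Since $i$ is a cofibration and a homotopy equivalence, there is $r:N\times\mathbb R^3\to M$ with $ri=\mathrm{id}$. Put
$$h=(r,\varphi):N\times\mathbb R^3\to M\times\mathbb R^3.$$
Then
$$h^{-1}(x,0)=\{i(x)\}\quad\text{for all }x\in M.\tag{6.1}$$
The proper homotopy $\big(r(y,tv),\ t\varphi(y,v)+(1-t)v\big)$ joins $r(-,0)\times\mathrm{id}$ to $h$. So $h$ is a proper homotopy equivalence.

### 6.2. The equivariant equivalence

Put
$$W=N^k,\quad W'=M^k,\quad E=W\times\mathbb R^{3k},\quad E'=W'\times\mathbb R^{3k},\quad D=(D^3)^k.$$
Let $K\subset W$ and $K'\subset W'$ be closed, with $f^k(K')\subset K$. By (6.1), $h^k$ is a map of triples
$$(E,\ E-K\times D,\ E-W\times D)\to(E',\ E'-K'\times0,\ E'-W'\times0).\tag{6.2}$$
On each side, take the mapping cone of the inclusion of the third space into the second. By excision, we obtain
$$c(K,K'):S^{3k}\wedge(W-K)_+\to S^{3k}\wedge(W'-K')_+,$$
naturally in $K$ and $K'$.

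**Lemma 6.1.** *If $f^k:K'\to K$ is a homotopy equivalence, so is $c(K,K')$.*

*Proof.* Write $H_*(E\mid C)=H_*(E,E-C)$. The map induced by $h^k$ factors as
$$H_*(E\mid K\times D)\to H_*(E\mid i^kK')\to H_*(E'\mid K'\times0).$$
By Alexander duality, the first map is restriction in Čech cohomology, with orientation coefficients, along $i^k:K'\to K\times D$. This is a homotopy equivalence, so the first map is an isomorphism.

The proper homotopy equivalence $h^k$ identifies orientation systems and locally finite fundamental classes. Hence
$$h^k_*\big((h^k)^*a\cap[E]\big)=a\cap[E']$$
for every class $a$ on $K'\times0$. Since $h^k:i^kK'\to K'\times0$ is a homeomorphism, the second map is also an isomorphism.

The same argument applies with $(W,W')$ in place of $(K,K')$. The five lemma for the triples (6.2) now shows that $c(K,K')$ is a homology isomorphism. Its source and target are simply connected. ∎

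Now take $K=\Delta_{\mathcal D}(N)$ and $K'=\Delta_{\mathcal D}(M)$. The functor $\Delta_{\mathcal D}$ preserves homotopies, so Lemma 6.1 applies. The map (6.2) and the excision maps are $G$-equivariant, and the sphere is $S^{3\rho}$.

Let $G_0\le G$ have $l$ orbits on $\{1,\dots,k\}$. On $G_0$-fixed points, the construction is the same construction for $h^l$. The closed subsets are corresponding unions of diagonals in $N^l$ and $M^l$, possibly empty or everything. By Lemma 6.1 we have an equivalence on every fixed set.

The spaces $F_{\mathcal D}(M)$ and $F_{\mathcal D}(N)$ are $G$-ENRs, so they have the $G$-homotopy type of $G$-CW complexes. The equivariant Whitehead theorem proves part 1.

### 6.3. Three suspensions

For $k=1$, the construction gives maps
$$c_O:S^3\wedge O_+\to S^3\wedge(f^{-1}O)_+,$$
natural in the open set $O\subset N$. Apply $c_{O_1},\dots,c_{O_k}$ in turn, using the same copy of $S^3$, as in (5.1). This gives natural maps
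$$S^3\wedge\Big(\prod_jO_j\Big)_+\to S^3\wedge\Big(\prod_jf^{-1}O_j\Big)_+.\tag{6.3}$$

Let $U=F_{\mathcal D}(N)$, and consider the poset of tuples $(O_1,\dots,O_k)$ with $\prod O_j\subset U$. The tuples whose product contains a given point of $U$ form a cofiltered poset, whose nerve is contractible. By the Seifert–van Kampen theorem [Lu, Theorem A.3.1], the homotopy colimits of $\prod O_j$ and $\prod f^{-1}O_j$ are therefore $U$ and $(f^k)^{-1}U$.

Take the colimit of (6.3), and compose with the inclusion $(f^k)^{-1}U\subset F_{\mathcal D}(M)$. We obtain
$$c':S^3\wedge F_{\mathcal D}(N)_+\to S^3\wedge F_{\mathcal D}(M)_+.$$

Put $v_O=\Sigma^{-3}\Sigma^\infty c_O$. The stabilization of (6.3) is naturally $\Sigma^3(v_{O_1}\wedge\dots\wedge v_{O_k})$. The stabilization of $c_{O_1}\wedge\dots\wedge c_{O_k}$ is naturally $\Sigma^{3k}(v_{O_1}\wedge\dots\wedge v_{O_k})$.

The products of the pairs defining the $c_{O_j}$ include into the pairs defining $c(K,K')$, compatibly with $h^k$ and with excision. So the colimit of the maps $c_{O_1}\wedge\dots\wedge c_{O_k}$, followed by the same inclusion, is $c(K,K')$.

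Thus $c'$ and $c(K,K')$ have the same stabilization up to a shift. By Lemma 6.1, $c'$ is a homology isomorphism. Its source and target are simply connected, which proves part 2. ∎
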